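\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corA}{Corollary A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Fl}{\mathbb{F}_\ell}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}
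\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\vol}{vol}

\title{A rank stability theorem for arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every number field $L$ there is an abelian variety $A$ over $\QQ$ such that $A(L)=A(\QQ)$ is infinite. This solves the rank stability problem for abelian varieties in all extensions of number fields.

The rank of $A(\QQ)$ is at most $4$, and the dimension of $A$ is bounded in terms of the degree of $L$. It follows that twelve copies of any integral representation of a finite Galois group of number fields form a Mordell--Weil lattice.
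\end{abstract}

\maketitle

\section{The rank stability problem}

When the ground field of an abelian variety is enlarged, its Mordell--Weil group may grow. This article is concerned with preventing such growth in an extension given in advance, while keeping the group infinite. We use the terminology of \cite{MR18,MRSh}.

\begin{definition}
Let $L/K$ be an extension of number fields. An abelian variety $A$ over $K$ is \emph{rank stable} in $L$ if $\rk A(L)=\rk A(K)$. It is \emph{diophantine stable} in $L$ if $A(L)=A(K)$.
\end{definition}

These notions owe much of their interest to Hilbert's tenth problem. If some abelian variety of positive rank over $K$ is rank stable in $L$, then $\CO_K$ is a diophantine subset of $\CO_L$. This was proved by Poonen \cite{Poonen} for elliptic curves of rank one, by Shlapentokh \cite{Shl} for elliptic curves of any positive rank, and by Mazur, Rubin and Shlapentokh \cite{MRSh} in general. One is led to ask whether the hypothesis can always be met.

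\begin{problem}\label{prob}
Given an extension $L/K$ of number fields, is there an abelian variety $A$ over $K$ with $\rk A(L)=\rk A(K)>0$?
\end{problem}

For cyclic extensions of prime degree, Mazur and Rubin \cite{MR10} deduced a positive answer from the finiteness of Tate--Shafarevich groups. Some special families of extensions have been treated unconditionally, for instance in \cite{GFP}.

The quadratic case is completely understood. Koymans and Pagano \cite{KP} combined descent with additive combinatorics to handle $K(\sqrt{-1})/K$ when $K$ has sufficiently many real places. Alp\"oge, Bhargava, Ho and Shnidman \cite{ABHS} then solved Problem~\ref{prob} for every quadratic extension, and Zywina \cite{Zywina} showed that an elliptic curve of rank one will do in this case.

Quadratic extensions suffice for the application to Hilbert's tenth problem, which has since been pushed further by Bhargava and Burungale \cite{BB}. They do not suffice for Problem~\ref{prob}: solutions for the steps of a tower do not combine to a solution for the tower, and most extensions have no intermediate fields at all. In the opposite direction, where $A$ is fixed and $L$ may be chosen, we refer to \cite{MR18,FN}.

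\subsection*{Main results}

We solve Problem~\ref{prob} for all extensions, with diophantine stability in place of rank stability. It is enough to treat $K=\QQ$, since $A(\QQ)\subseteq A(K)\subseteq A(L)$.

\begin{thmA}
For every number field $L$ there is an abelian variety $A$ over $\QQ$ such that $A(L)=A(\QQ)$ is infinite.

In fact there are infinitely many pairwise non-isogenous such $A$ with $1\le \rk A(\QQ)\le 4$.
\end{thmA}

One should not expect to achieve rank one for every $L$ (see Remark~\ref{rem:parity}). Because the bound on the rank is absolute, Theorem~A also determines, up to a fixed multiplicity, which Galois modules are Mordell--Weil lattices.

\begin{corA}
Let $L/K$ be a Galois extension of number fields, and let $\Lambda$ be a $\ZZ[\Gal(L/K)]$-module that is free of finite rank over $\ZZ$. There is an abelian variety $B$ over $K$ with $B(L)/B(L)_{\mathrm{tors}}\cong\Lambda^{\oplus 12}$ as Galois modules.
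\end{corA}

The varieties in Theorem~A are Weil restrictions of Jacobians. Throughout, $\ell$ is an odd prime, $\zeta$ is a primitive $\ell$-th root of unity, and $J_n$ is the Jacobian of the curve
\[
C_n\colon\quad y(y+n)=x^\ell .
\]

\begin{thmB}
Let $L\neq\QQ$ be a Galois number field of degree prime to $\ell$ with $L\cap\QQ(\zeta)=\QQ$. There are a number field $k$ of degree $\ell-1$, linearly disjoint from $L(\zeta)$, and an element $n\in k^\times$ such that
\[
J_n(Lk)=J_n(k)\qquad\text{and}\qquad 1\le\rk J_n(k)\le 4 .
\]
With $k$ fixed, one can moreover arrange that $\ell\nmid v(n)$ for a place $v$ of $k$ which splits completely in $Lk(\zeta)$ and has arbitrarily large residue characteristic.
\end{thmB}

The last assertion allows us to go beyond number fields.

\begin{corB}
For every finitely generated field $L$ of characteristic $0$ there is an abelian variety $A$ over $\QQ$ such that $A(L)=A(\QQ)$ is infinite.
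\end{corB}

None of the proofs uses the finiteness of Tate--Shafarevich groups or the parity conjecture.

\subsection*{Strategy and outline}

A solution of $a+b=c$ gives a point on $C_n$ for $n=b(ac)^{(\ell-1)/2}$. If $a$, $b$ and $c$ have few prime factors, a $(1-\zeta)$-descent bounds the rank of $J_n$. The use of these curves together with a three-term equation comes from \cite{ABHS}. From \cite{KP} we take the idea of preparing a Selmer group of a suitable size, which the primes dividing $abc$ then cut down. Sections~\ref{sec:curves} and~\ref{sec:selmer} set up the descent. The auxiliary field $k$ is chosen so that, for each non-trivial representation of the Galois group, the descent has as many equations as unknowns.

In a general extension there is a further difficulty. The effect of twisting at a prime depends on the residue symbols between the conjugate primes above it. These are spins in the sense of \cite{FIMR}, and the Chebotarev theorem does not control them. In Section~\ref{sec:spin} we prescribe the Galois module structure of the Selmer group without knowing any spin. A pigeonhole argument, related to the doubling method of Khare, Larsen and Ramakrishna \cite{KLR}, shows that some value of the spin is compatible with all conditions that we need. Using the primes in groups of three then cancels this value.

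The primes dividing $abc$ must satisfy non-abelian splitting conditions. Over $\QQ$, linear equations in such primes were solved by Kane \cite{Kane}, but we have to work over $k$. We allow two prime factors in each of $a$, $b$ and $c$, which makes the circle method short. For a finite set $S$ of finite places of $k$ and a finite extension $M/k$, write $M_S=\prod_{v\in S}M\otimes_k k_v$. Call $\Pi\in M^\times$ an \emph{$S$-prime} if it generates a prime ideal of $\CO_{M,S}$ of residue degree one over $\QQ$. We prove the following in Section~\ref{sec:circle}.

\begin{thmC}
Let $M/k$ be a Galois extension of number fields, and let $S$ be a finite set of finite places of $k$ containing those above $2$ and those ramified in $M$. Suppose that $\xi_1,\dots,\xi_6\in M_S^\times$ satisfy
\begin{equation}\label{eq:norms}
\Nm_{M/k}(\xi_1\xi_2)+\Nm_{M/k}(\xi_3\xi_4)=\Nm_{M/k}(\xi_5\xi_6).
\end{equation}
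Then the same equation has a solution in $S$-primes $\Pi_1,\dots,\Pi_6$ of $M$ with $\Pi_j\in\xi_j(M_S^\times)^\ell$ for all $j$.
\end{thmC}

The remaining statements are deduced in Section~\ref{sec:proofs}. Our method needs a prime $\ell$ that does not divide the order of the Galois group, so the dimension of $A$ depends on $L$. In particular, it does not answer the following sharper form of Problem~\ref{prob}.

\begin{question}
Is there, for every number field $L$, an elliptic curve $E$ over $\QQ$ with $\rk E(L)=\rk E(\QQ)>0$?
\end{question}

\section{Generalities about the curves $C_n$}\label{sec:curves}

The curves $C_n$ are twists of a quotient of the Fermat curve of degree $\ell$, and descent on their Jacobians is classical; see \cite{McCallum,Schaefer}. For a ring $E$ we abbreviate $E^\times/(E^\times)^\ell$ to $E^\times/\ell$.

Let $E$ be a field of characteristic $0$ and $n\in E^\times$. The smooth projective curve $C_n$ has genus $(\ell-1)/2$ and one point $\infty$ at infinity. The divisor of $y$ is $\ell\cdot((0,0)-\infty)$. By Weil reciprocity, evaluating $y$ on divisors of degree zero defines a homomorphism
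\[
\partial\colon J_n(E)\longrightarrow E^\times/\ell ,
\]
which is functorial in $E$. Over $E(\zeta)$, the automorphism $(x,y)\mapsto(\zeta x,y)$ gives an action of $\ZZ[\zeta]$ on $J_n$, and $\lambda=1-\zeta$ is an isogeny of degree $\ell$.

\begin{proposition}\label{prop:descent}
The map $\partial$ has the following properties.
\begin{enumerate}
\item If $P\in C_n(E)$ is an affine point with $y(P)\ne0$, then $\partial(P-\infty)=y(P)$. The image of $\partial$ contains $n$, and it depends only on the class of $n$ in $E^\times/\ell$.
\item If $\zeta\in E$, then $J_n(E)[\lambda]$ has order $\ell$ and $\ker\partial=\lambda J_n(E)$.
\item If $E$ is a $p$-adic field containing $\zeta$, then the image of $\partial$ is isotropic for the $\ell$-th Hilbert symbol. If in addition $p\neq\ell$ and $n$ is a unit, then the image consists of classes of units.
\end{enumerate}
\end{proposition}

\begin{proof}
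(1) The function $y\cdot(x^{(\ell-1)/2}/y)^\ell=(1+n/y)^{(\ell-1)/2}$ takes the value $1$ at $\infty$, which gives the formula. For $P=(0,-n)$ we obtain the class of $n$. The isomorphism $C_n\to C_{nt^\ell}$, $(x,y)\mapsto(t^2x,t^\ell y)$, commutes with $\partial$.

(2) The class of $(0,0)-\infty$ is non-zero and fixed by $\zeta$, so it generates $J_n[\lambda]$. By \cite[\S2]{Schaefer}, $\partial$ is therefore the Kummer map of the isogeny dual to $\lambda$, whose kernel is identified with $\mu_\ell$ by the Weil pairing. Under the principal polarisation this dual is $1-\zeta^{-1}$, a unit multiple of $\lambda$.

(3) The Kummer images of an isogeny and of its dual annihilate each other by Tate's local duality \cite[\S I.3]{Milne}. Here the two images coincide, and the cup product is a non-zero multiple of the Hilbert symbol. If $p\ne\ell$ and $n$ is a unit, then $C_n$ has good reduction, so the Kummer image is unramified.
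\end{proof}

We need the image of $\partial$ over a local field as a Galois module. The trivial module is denoted by $\Fl$.

\begin{lemma}\label{lem:local}
Let $E'/E$ be a Galois extension of $p$-adic fields whose group $D$ has order prime to $\ell$. Assume that $\zeta\in E$, and let $n\in E^\times$. Put $m=[E:\QQ_\ell]$ if $p=\ell$, and $m=0$ otherwise. Then there are isomorphisms of $\Fl[D]$-modules
\[
E'^\times/\ell\cong\Fl^{2}\oplus\Fl[D]^{m},\qquad \partial J_n(E')\cong\Fl\oplus\Fl[D]^{m/2}.
\]
\end{lemma}

\begin{proof}
For a $D$-module $B$ and an endomorphism $f$ of $B$ with finite kernel and cokernel, put $\chi(B,f)=[\coker f]-[\ker f]$ in the Grothendieck group of finite $D$-modules. This class is additive in exact sequences and vanishes if $B$ is finite.

By the logarithm and the normal basis theorem, $\CO_{E'}^\times$ has a submodule of finite index isomorphic to $\ZZ_p[D]^{[E:\QQ_p]}$. Hence $\chi(E'^\times,\ell)=[\Fl]+m[\Fl[D]]$. For the same reason, $J_n(E')$ has a $\ZZ[\zeta][D]$-submodule of finite index isomorphic to $\Lambda\otimes_\ZZ\ZZ[D]$, where $\Lambda$ is a $\ZZ[\zeta]$-stable $\ZZ_p$-lattice in the Lie algebra of $J_n$ over $E$. If $p\neq\ell$, then $\lambda$ is invertible on $\Lambda$. If $p=\ell$, then $\Lambda$ has $\ZZ_\ell$-rank $m(\ell-1)/2$, so it is free of rank $m/2$ over $\ZZ_\ell[\zeta]$. In both cases $\chi(J_n(E'),\lambda)=\frac m2[\Fl[D]]$.

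The kernels $\mu_\ell$ and $J_n[\lambda]$ are both isomorphic to $\Fl$. The claim follows because $\Fl[D]$ is semisimple.
\end{proof}

\begin{lemma}\label{lem:ramified}
Let $E$ be a $p$-adic field containing $\zeta$, with $p\ne\ell$, and let $n\in E^\times$ have valuation prime to $\ell$.
\begin{enumerate}
\item The image of $\partial$ is the line spanned by $n$.
\item For each prime $r\neq p$, some element of the inertia group of $E$ acts as $\zeta$ on the Tate module $T_rJ_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The image of $\partial$ is a line by Lemma~\ref{lem:local}, and it contains the non-trivial class $n$. The isomorphism $(x,y)\mapsto(xn^{-2/\ell},y/n)$ shows that $J_n$ is the twist of $J_1$ by a character with values in $\mu_\ell\subset\ZZ[\zeta]^\times$ that cuts out $E(n^{1/\ell})$. This extension is totally ramified, while $J_1$ has good reduction. This proves (2).
\end{proof}

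\section{Generalities about Selmer maps}\label{sec:selmer}

In this section and the next, $k$ is a totally imaginary number field and $N/k$ is a Galois extension whose group $G$ has order prime to $\ell$. We assume that $M=N(\zeta)$ is quadratic over $N$. The generator $\iota$ of $\Gal(M/N)$ is then central in $\Gal(M/k)$ and inverts $\zeta$. The ring $R=\Fl[G]$ is semisimple. All $R$-modules are left modules and are written additively.

\begin{definition}
A finite set $S$ of finite places of $k$ is \emph{admissible} if
\begin{enumerate}
\item $S$ contains the places above $2\ell$ and the places ramified in $N$;
\item $k_v$ contains the $\ell$-th roots of unity for every $v\in S$;
\item the order of $\Pic(\CO_{M,S})$ is prime to $\ell$.
\end{enumerate}
\end{definition}

An admissible set stays admissible when places that split completely in $M$ are added to it. Let $S$ be admissible. We put
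\[
H_v=(N\otimes_kk_v)^\times/\ell,\qquad H_S=\bigoplus_{v\in S}H_v,\qquad \widetilde H_S=M_S^\times/\ell .
\]
Let $U_S\subset N^\times/\ell$ and $\widetilde U_S\subset M^\times/\ell$ consist of the classes whose valuation is divisible by $\ell$ at every finite place not above $S$. Superscripts $\pm$ denote eigenspaces of $\iota$. Since $[M:k]$ is prime to $\ell$, we have
\[
H_S=\widetilde H_S^+,\qquad U_S=\widetilde U_S^+,\qquad k_S^\times/\ell=H_S^G .
\]
The product of the Hilbert symbols at the places of $M$ above $S$ is a perfect, Galois-equivariant pairing $\langle\ ,\ \rangle$ on $\widetilde H_S$ with values in $\mu_\ell$.

\begin{lemma}\label{lem:pairing}
Let $S$ be admissible.
\begin{enumerate}
\item We have $U_S=\CO_{N,S}^\times/\ell$.
\item The map $\widetilde U_S\to\widetilde H_S$ is injective, and its image is isotropic.
\item The spaces $H_S$ and $\widetilde H_S^-$ are isotropic and dual to each other.
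\end{enumerate}
\end{lemma}

\begin{proof}
The kernel of $\Pic(\CO_{N,S})\to\Pic(\CO_{M,S})$ is killed by $2$. Thus $\Pic(\CO_{N,S})$ has no $\ell$-torsion, which gives (1). If $z\in\widetilde U_S$ is trivial in $\widetilde H_S$, then $M(z^{1/\ell})/M$ is unramified everywhere and split above $S$, so it is trivial by class field theory. The isotropy in (2) is Hilbert reciprocity. Finally, $\langle\iota z,\iota z'\rangle=\langle z,z'\rangle^{-1}$, which implies (3).
\end{proof}

\begin{definition}
A \emph{twisting datum} on $S$ is a family $\nu=(\nu_v)_{v\in S}$ with $\nu_v\in k_v^\times/\ell$. We associate with it the $R$-modules
\[
W_v=\bigoplus_{w\mid v}\partial J_{\nu_v}(N_w)\subset H_v,\qquad Q(\nu)=\bigoplus_{v\in S}H_v/W_v .
\]
The \emph{Selmer map} of $\nu$ is the localisation map $\sigma_\nu\colon U_S\to Q(\nu)$.
\end{definition}

The source and the target of a Selmer map differ only by one copy of the trivial module.

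\begin{proposition}\label{prop:balance}
Let $\nu$ be a twisting datum on an admissible set $S$, and let $D_v\subset G$ be a decomposition group at $v$. Then
\[
U_S\oplus\Fl\;\cong\;R^{[k:\QQ]/2}\oplus\bigoplus_{v\in S}\Fl[G/D_v]\;\cong\;Q(\nu).
\]
In particular, $\coker\sigma_\nu\cong\ker\sigma_\nu\oplus\Fl$.
\end{proposition}

\begin{proof}
By Dirichlet's unit theorem, $(\CO_{N,S}^\times\oplus\ZZ)\otimes\QQ$ is the permutation representation on the places of $N$ that are infinite or lie above $S$. The field $k$ has $[k:\QQ]/2$ infinite places, all with trivial decomposition group. The group $\CO_{N,S}^\times$ has no $\ell$-torsion, and the reduction modulo $\ell$ of a $\ZZ[G]$-lattice depends only on its rational representation. This gives the first isomorphism.

By Lemma~\ref{lem:local}, $H_v/W_v$ is isomorphic to $\Fl[G/D_v]$ for $v\nmid\ell$, and to $\Fl[G/D_v]\oplus R^{[k_v:\QQ_\ell]/2}$ for $v\mid\ell$. Summing over $v$ gives the second isomorphism. The last claim follows by semisimplicity.
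\end{proof}

\begin{proposition}\label{prop:bound}
Let $S$ be admissible, let $n\in\CO_{k,S}^\times$, and let $\nu$ be the twisting datum given by $n$. Suppose that $\ker\sigma_\nu\cong\Fl^s$. Then $J_n(M)/\lambda J_n(M)$ has dimension at most $2s+1$, and $\Gal(M/k(\zeta))$ acts trivially on it.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:descent}, $\partial$ identifies $J_n(M)/\lambda J_n(M)$ with a $\Gal(M/k)$-stable subspace $\Sigma=\Sigma^+\oplus\Sigma^-$ of $\widetilde U_S$. Every place of $N$ above $S$ splits in $M$, so $M$ and $N$ have the same completions there. It follows that $\Sigma^+\subseteq\ker\sigma_\nu$.

Let $z\in\Sigma^-$. The character $\langle z,\cdot\rangle$ of $H_S$ is trivial on $U_S$ by Lemma~\ref{lem:pairing}(2), and on every $W_v$ by Proposition~\ref{prop:descent}(3). We obtain a map $\Sigma^-\to\Hom(\coker\sigma_\nu,\mu_\ell)$. It is Galois-equivariant, and it is injective by Lemma~\ref{lem:pairing}(2) and (3). Since $\coker\sigma_\nu\cong\Fl^{s+1}$ by Proposition~\ref{prop:balance}, both assertions follow.
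\end{proof}

\section{Selmer maps with prescribed kernel}\label{sec:spin}

We now study how the kernel of a Selmer map changes when split places are added to an admissible set $S$.

Let $\fp\notin S$ be a finite place of $k$ that splits completely in $M$. A place $\fP$ of $N$ above $\fp$ determines an isomorphism $H_\fp\cong R\otimes(k_\fp^\times/\ell)$, under which $1\otimes(k_\fp^\times/\ell)$ is the factor at $\fP$. Choose a uniformiser $\varpi$ of $k_\fp$ and a unit $u$ that is not an $\ell$-th power. Every $z\in H_\fp$ can be written uniquely as
\[
z=\val(z)\otimes\varpi+\res(z)\otimes u ,
\]
and the maps $\val,\res\colon H_\fp\to R$ are $R$-linear. We also apply them to elements of $N^\times/\ell$.

\begin{definition}
A \emph{marked prime} over $S$ consists of $(\fp,\fP,\varpi,u)$ as above and a class $y\in U_{S\cup\{\fp\}}$ with $\val(y)=1$. Its \emph{type} is the pair $(h,\beta)$, where $h\in H_S$ is the image of $y$ and $\beta\in\Hom_R(U_S,R)$ is the restriction of $\res$. Its \emph{spin} is $\res(y)\in R$.
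\end{definition}

Whenever several marked primes are considered together, their places $\fp_i$ are understood to be distinct, and we write $y_i$, $\val_i$, $\res_i$ for their data. Since $\val_j(y_i)=\delta_{ij}$, we have
\begin{equation}\label{eq:split}
U_{S\cup\{\fp_1,\dots,\fp_r\}}=U_S\oplus Ry_1\oplus\dots\oplus Ry_r ,
\end{equation}
with each $Ry_i$ free. The type of a marked prime can be fixed by a congruence condition in $M$.

\begin{lemma}\label{lem:type}
Let $S$ be admissible, $h\in H_S$ and $\beta\in\Hom_R(U_S,R)$.
\begin{enumerate}
\item There is $\xi\in M_S^\times$ such that, for every $S$-prime $\Pi\in\xi(M_S^\times)^\ell$, the place of $k$ below $\Pi\CO_{M,S}$ underlies a marked prime of type $(h,\beta)$. Such $S$-primes exist.
\item If $t\in\Nm_{M/k}(M_S^\times)$ has class $\sum_{g\in G}gh$ in $H_S$, then $\xi$ can be chosen with $\Nm_{M/k}(\xi)=t$.
\end{enumerate}
\end{lemma}

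\begin{proof}
(1) Let $\beta^0(z)\in\Fl$ be the coefficient of $1\in G$ in $\beta(z)$. The linear form $\beta^0$ determines the $R$-linear map $\beta$. For $\xi\in\widetilde H_S$, we have $\Nm_{M/N}(\xi)=2\xi^+$, while the character $\langle\cdot,\xi\rangle$ of $H_S$ depends only on $\xi^-$. By Lemma~\ref{lem:pairing}, every character of $U_S$ arises from some $\xi^-$. We can therefore choose $\xi\in M_S^\times$ with
\[
\Nm_{M/N}(\xi)=h\ \text{ in }H_S,\qquad \langle z,\xi\rangle=\zeta^{\beta^0(z)}\ \text{ for all }z\in U_S .
\]

By Dirichlet's theorem for ray classes, $\xi(M_S^\times)^\ell$ contains $S$-primes. Let $\Pi$ be one, put $\fQ=\Pi\CO_{M,S}$, and let $\fP$ and $\fp$ be the primes of $N$ and $k$ below $\fQ$. Then $\fp$ splits completely in $M$, and $y=\Nm_{M/N}(\Pi)$ generates $\fP$ in $\CO_{N,S}$ and has image $h$. Take any uniformiser $\varpi$, and take a unit $u\in k_\fp=M_\fQ$ with Hilbert symbol $(u,\Pi)_\fQ=\zeta^{-1}$. For $z\in U_S$, Hilbert reciprocity gives
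\[
(z,\Pi)_\fQ=\langle z,\xi\rangle^{-1}=\zeta^{-\beta^0(z)} .
\]
As $z$ is the class of a unit at $\fP$, it is the class of $u^{\beta^0(z)}$. Thus $\res$ restricts to $\beta$.

(2) We have $t/\Nm_{M/k}(\xi)=x^\ell$ for some $x\in k_S^\times$. Both $x^\ell$ and $x^{[M:k]}$ are norms from $M_S^\times$, so $x=\Nm_{M/k}(\xi')$ for some $\xi'$. Replace $\xi$ by $\xi\xi'^\ell$.
\end{proof}

The lemma says nothing about the spin. We next show that, after a suitable value of the spin has been fixed for each type, all mutual symbols remain free.

\begin{lemma}\label{lem:matrix}
Let $S$ be admissible. One can attach to each type $\tau\in H_S\times\Hom_R(U_S,R)$ an element $s_\tau\in R$ with the following property. For any types $\tau_1,\dots,\tau_r$ and any $r\times r$ matrix $(m_{ij})$ over $R$ with $m_{ii}=s_{\tau_i}$, there are marked primes over $S$ of types $\tau_1,\dots,\tau_r$ with $\res_j(y_i)=m_{ij}$ for all $i,j$.
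\end{lemma}

\begin{proof}
A \emph{pattern} on a finite set $X$ of marked primes is a function $X\to R^2$. A further marked prime \emph{matches} the pattern if, for each member $i$ of $X$, the pair $(\res_i(y),\res(y_i))$ is the value of the pattern at $i$.

Every pattern is matched by a marked prime of any given type $(h,\beta)$. Indeed, let $S'$ be the union of $S$ and the places of $X$, and let $(r_i,r_i')$ be the values of the pattern. Apply Lemma~\ref{lem:type} to $S'$, to the element $(h,(r_i\otimes u_i)_i)$ of $H_{S'}$, and to the extension of $\beta$ that sends $y_i$ to $r_i'$, which exists by \eqref{eq:split}. The resulting class $y$ satisfies $\val_i(y)=0$ for all $i$, so it defines a marked prime over $S$.

Call a pattern \emph{rich} for $(\tau,s)$ if each of its extensions to a finite set of marked primes is matched by a marked prime of type $\tau$ and spin $s$. We claim that, given $\tau$, every pattern extends to one that is rich for $(\tau,s)$ for some $s$. Suppose not. Running through the finitely many $s\in R$, we can then extend the pattern step by step, each time excluding matches of type $\tau$ and spin $s$. The final pattern has no match of type $\tau$ at all, which is a contradiction.

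Extensions of rich patterns are rich. Applying the claim to the finitely many types in turn, we obtain one finite set $X$ and, for each $\tau$, a pattern $p_\tau$ on $X$ that is rich for some $(\tau,s_\tau)$. The required marked primes are now chosen one after another. The $i$-th has type $\tau_i$ and spin $s_{\tau_i}$, and it matches the extension of $p_{\tau_i}$ whose value at the $j$-th is $(m_{ij},m_{ji})$ for each $j<i$.
\end{proof}

\begin{proposition}\label{prop:kernel}
Let $\nu$ be a twisting datum on an admissible set $S$, and let $V$ be an $R$-submodule of $U_S$. Then $\nu$ extends to a twisting datum $\nu'$ on an admissible set $S'\supseteq S$ such that $\ker\sigma_{\nu'}\cong V$. Moreover, every $v\in S'\setminus S$ splits completely in $M$, and $\nu'_v$ is the class of a uniformiser.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:balance} and semisimplicity, there is an $R$-linear map $\Phi\colon U_S\to Q(\nu)$ with kernel $V$. As $U_S$ is projective, we can write
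\[
\Phi(z)-\sigma_\nu(z)=\sum_{i}\beta_i(z)\,\overline h_i ,
\]
a finite sum with $\beta_i\in\Hom_R(U_S,R)$ and $h_i\in H_S$, where the bar denotes the image in $Q(\nu)$.

For each pair $(h,\beta)=(h_i,\beta_i)$ we use three marked primes, of types $(h,\beta)$, $(0,0)$ and $(0,0)$. Put $s=s_{(h,\beta)}$ and $s_0=s_{(0,0)}$. By Lemma~\ref{lem:matrix}, we may assume that the matrix of symbols of all these primes is block diagonal, with blocks
\[
\begin{pmatrix}
s & s+1 & 0\\
s_0 & s_0 & 1\\
s_0^2-1 & s_0^2-1 & s_0
\end{pmatrix}.
\]
Let $S'$ be the union of $S$ and their places, and put $\nu'_\fp=\varpi$ at each new place $\fp$. By Lemma~\ref{lem:ramified}(1), $W_\fp=R\otimes\varpi$ is the kernel of $\res$.

By \eqref{eq:split}, an element of $U_{S'}$ is the sum of some $z\in U_S$ and of one term $x_1y_1+x_2y_2+x_3y_3$ for each block, with $x_j\in R$. The local conditions at the three places of a block are
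\begin{align*}
\beta(z)+x_1s+x_2s_0+x_3(s_0^2-1)&=0,\\
x_1(s+1)+x_2s_0+x_3(s_0^2-1)&=0,\\
x_2+x_3s_0&=0.
\end{align*}
Their unique solution is $x_1=\beta(z)$, $x_3=x_1(s+1)$, $x_2=-x_3s_0$. The classes $y_2$ and $y_3$ are trivial in $H_S$. Hence the remaining conditions, at the places of $S$, say that $\sigma_\nu(z)+\sum_i\beta_i(z)\overline h_i=0$. Projection to $U_S$ thus maps $\ker\sigma_{\nu'}$ isomorphically onto $\ker\Phi=V$.
\end{proof}

\section{A three-term equation in norms of primes}\label{sec:circle}

This section is independent of the previous ones. Its input is the Siegel--Walfisz theorem for prime elements, together with an elementary lemma of Vinogradov. We write $M_\RR=M\otimes_\QQ\RR$ and $\ee(x)=\exp(2\pi ix)$, and $\|x\|$ is the distance from $x$ to $\ZZ$. For an ideal $\fq$, let $|\fq|$ be its absolute norm and $\varphi(\fq)$ the number of invertible residue classes.

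\begin{theorem}[Mitsui \cite{Mitsui}; see also \cite{Kai}]\label{thm:mitsui}
Let $\fa$ be a non-zero ideal of $\CO_M$, and fix a norm on $M_\RR$. There is $\kappa>0$ such that the following holds for every $B>0$. Let $X\ge 3$, let $\Omega\subset M_\RR$ be a convex subset of the ball of radius $X$ about $0$, let $\fq$ be an ideal with $0<|\fq|\le(\log X)^B$, and let $\alpha$ generate $\fa/\fq\fa$. Then
\[
\sum_{\substack{\Pi\in\Omega\cap(\alpha+\fq\fa)\\ \Pi\fa^{-1}\text{ prime}}}\log|\Pi\fa^{-1}|
=\kappa\,\frac{\vol(\Omega)}{\varphi(\fq)}+O_{M,\fa,B}\bigl(X^{[M:\QQ]}(\log X)^{-B}\bigr).
\]
\end{theorem}

\begin{lemma}[{\cite[Lemma~3.2]{GT}}]\label{lem:vinogradov}
Let $\theta\in\RR$, $0<\delta<1/2$ and $0<\varepsilon\le\delta/2$. Suppose that $m\theta$ lies in a fixed arc of $\RR/\ZZ$ of length $\varepsilon$ for at least $\delta Y$ integers $1\le m\le Y$. Then there is a positive integer $q\ll\delta^{-O(1)}$ with $\|q\theta\|\ll\varepsilon\delta^{-O(1)}/Y$.
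\end{lemma}

\begin{proof}[Proof of Theorem~C]
Write $\Nm=\Nm_{M/k}$ and $d=[k:\QQ]$. Identify $\CO_k$ with $\ZZ^d$ using a basis whose first element is $1$. Let $X$ be large, and put
\[
Y=X^{[M:k]},\qquad Z=Y^2,\qquad \mathcal L=\log X .
\]

After multiplying all $\xi_j$ by the same $\ell$-th power, we may assume that they are integral. Let $\fa_j\subset\CO_M$ be the ideal, supported above $S$, with the same valuations as $\xi_j$. Choose an ideal $\fm$ of $\CO_M$, divisible by exactly the primes above $S$, such that the group $K_\fm\subset M_S^\times$ of units congruent to $1$ modulo $\fm$ consists of $\ell$-th powers. Let $\mathcal P_j$ be the set of $S$-primes in $\xi_jK_\fm$.

Fix smooth functions $w_j\ge0$ with compact support in $M_\RR^\times$, such that $w_j(1)>0$ for $j\le5$ and $w_6(2^{1/[M:k]})>0$. For $x,z\in\CO_k$ and $i=1,2,3$ put
\[
\alpha_j(x)=\sum_{\Pi\in\mathcal P_j,\ \Nm\Pi=x}w_j(\Pi/X)\log|\Pi\fa_j^{-1}|,\qquad
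f_i(z)=\sum_{xx'=z}\alpha_{2i-1}(x)\alpha_{2i}(x').
\]
The function $\alpha_j$ is supported in a box of side $O(Y)$, and $f_i$ in a box of side $O(Z)$. An ideal has only $O(1)$ generators all of whose archimedean absolute values are of a given order of magnitude. Moreover, $x$ leaves $O(1)$ choices for the ideal $(\Pi)$, and $z$ leaves at most two for the ideal $(x)$. Hence $\alpha_j\ll\mathcal L$ and $f_i\ll\mathcal L^2$.

For $\theta\in(\RR/\ZZ)^d$ let $F_i(\theta)=\sum_zf_i(z)\ee(\theta\cdot z)$. It suffices to show that
\[
I=\sum_{z_1+z_2=z_3}f_1(z_1)f_2(z_2)f_3(z_3)=\int_{(\RR/\ZZ)^d}F_1F_2\overline{F_3}\,d\theta
\]
is positive for large $X$. Put $Q=\mathcal L^C$ with a large constant $C$. The major arcs are the sets $\theta_0+[-Q/Z,Q/Z]^d$, where $\theta_0$ is a torsion point of order at most $Q$. They are disjoint for large $X$.

\emph{Minor arcs.} Put $\eta=\mathcal L^{-7}$ and suppose that $|F_1(\theta)|\ge\eta Z^d\mathcal L^2$. We apply the Cauchy--Schwarz inequality in the variable $x$, expand the square, and sum over the first coordinate of $x$. This gives
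\[
|F_1(\theta)|^2\ll Y^{3d-1}\mathcal L^4\sum_{h}\min\bigl(Y,\|\theta\cdot h\|^{-1}\bigr),
\]
where $h\in\CO_k$ runs over a box of side $O(Y)$. It follows that $\|\theta\cdot h\|\ll\eta^{-2}Y^{-1}$ for $\gg\eta^2Y^d$ of these $h$. For each $r\le d$, some line parallel to the $r$-th axis contains $\gg\eta^2Y$ of them. Lemma~\ref{lem:vinogradov} yields a positive integer $q_r\ll\eta^{-O(1)}$ with $\|q_r\theta_r\|\ll\eta^{-O(1)}Z^{-1}$. If $C$ is large enough, then $\theta$ lies in a major arc.

By Parseval's identity, $\int|F_i|^2\ll Z^d\mathcal L^4$. The complement of the major arcs therefore contributes $O(\eta Z^{2d}\mathcal L^6)=o(Z^{2d})$ to $I$.

\emph{Major arcs.} Give $\mathcal K_j=\xi_jK_\fm\times\prod_{w\nmid S}\CO_{M_w}^\times$ its invariant probability measure. Let $\mu_i$ be the image of the measure on $\mathcal K_{2i-1}\times\mathcal K_{2i}$ under $(u,u')\mapsto\Nm(uu')$. The norm is open, and it is surjective on units outside $S$. So $\mu_i$ is the product of the normalised Haar measures on $\CO_{k_v}^\times$, for $v\notin S$, and on the compact open set
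\[
B_i=\Nm(\xi_{2i-1}\xi_{2i})\Nm(K_\fm)\subset\prod_{v\in S}\CO_{k_v}.
\]
The same map is a submersion $M_\RR^\times\times M_\RR^\times\to k_\RR$. It sends the density $w_{2i-1}\otimes w_{2i}$ to a smooth, compactly supported density $\rho_i\ge0$, and $\rho_1(1)$, $\rho_2(1)$, $\rho_3(2)$ are positive.

Let $\theta=\theta_0+\gamma/Z$, where $\theta_0$ has order $q\le Q$ and $\gamma\in[-Q,Q]^d$. Then
\[
\ee\bigl(\theta\cdot\Nm(\Pi\Pi')\bigr)=\ee\bigl(\theta_0\cdot\Nm(\Pi\Pi')\bigr)\,\ee\bigl(\gamma\cdot\Nm(\Pi\Pi'/X^2)\bigr).
\]
The first factor depends only on $\Pi$ and $\Pi'$ modulo $q$. On the supports of the weights, the second has Lipschitz constant $O(Q)$ as a function of $(\Pi/X,\Pi'/X)$. We split each variable into classes modulo $q\fm\fa_j$ and into cubes of side $X\mathcal L^{-B'}$, with $B'$ large, and apply Theorem~\ref{thm:mitsui}. The classes that occur are those in the image of $\mathcal K_j$, and they all have the same measure. Prime ideals of residue degree greater than one are negligible, since only $O(Y^{d/2})$ of them have norm $O(Y^d)$. We obtain, for every $B>0$,
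\[
F_i(\theta)=\kappa_iZ^d\,\widehat\mu_i(\theta_0)\,\widehat\rho_i(\gamma)+O_B(Z^d\mathcal L^{-B}),
\]
with constants $\kappa_i>0$. Here a hat denotes the Fourier transform, and torsion points of $(\RR/\ZZ)^d$ are regarded as characters of $\prod_{v\nmid\infty}\CO_{k_v}$. The major arcs have total measure $O(Q^{2d+1}Z^{-d})$, so
\[
\frac{I}{\kappa_1\kappa_2\kappa_3Z^{2d}}=
\Bigl(\sum_{\operatorname{ord}\theta_0\le Q}\widehat\mu_1\widehat\mu_2\overline{\widehat\mu_3}(\theta_0)\Bigr)
\Bigl(\int_{[-Q,Q]^d}\widehat\rho_1\widehat\rho_2\overline{\widehat\rho_3}\,d\gamma\Bigr)+o(1).
\]

The integral tends to $\iint\rho_1(s)\rho_2(t)\rho_3(s+t)\,ds\,dt>0$. To treat the sum, let $q_v\ge3$ be the cardinality of the residue field at $v\notin S$. The local factor of $\widehat\mu_i$ at $v$ equals $1$ at the trivial character, $-1/(q_v-1)$ at the $q_v-1$ characters of conductor $v$, and $0$ at all others. The factor at $S$ has finite support. Thus the sum converges absolutely as $Q\to\infty$, with limit
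\[
c_S\prod_{v\notin S}\bigl(1-(q_v-1)^{-2}\bigr).
\]
By Fourier inversion, $c_S$ is a positive multiple of the measure of $\{(s,t)\in B_1\times B_2: s+t\in B_3\}$. This set is open, and it is non-empty by \eqref{eq:norms}. Hence the limit is positive and $I\gg Z^{2d}$.
\end{proof}

\section{Rank stability and Weil restriction}\label{sec:proofs}

We can now construct the Jacobians of Theorem~B.

\begin{proof}[Proof of Theorem~B]
\emph{The field $k$.} Choose a prime $p_0\nmid2\ell\operatorname{disc}(L)$. Choose a monic polynomial over $\QQ$ of degree $\ell-1$ that is Eisenstein at $p_0$ and very close to the $\ell$-th cyclotomic polynomial at $\infty$ and at the primes dividing $2\ell\operatorname{disc}(L)$. Let $k$ be generated by one of its roots. Then $k$ is totally imaginary. By Krasner's lemma, $k_v$ contains the $\ell$-th roots of unity for all $v\mid2\ell\operatorname{disc}(L)$. The prime $p_0$ is totally ramified in $k$ and unramified in $L(\zeta)$, so these two fields are linearly disjoint.

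Put $N=Lk(\zeta+\zeta^{-1})$ and $M=Lk(\zeta)$. Then
\[
\Gal(M/k)=\Gal(L/\QQ)\times\Gal(\QQ(\zeta)/\QQ),
\]
and we are in the setting of Section~\ref{sec:selmer}. Let $e=1-|G|^{-1}\sum_{g\in G}g$, so that $R=eR\oplus\Fl$. We have $eR\ne0$ because $L\neq\QQ$.

\emph{The twisting datum.} Let $S_0$ consist of the places above $2\ell\operatorname{disc}(L)$ and of enough places, completely split in $M$, to make $S_0$ admissible. This is possible because every ideal class of $M$ contains infinitely many primes of degree one. We also require $S_0$ to contain six completely split places $v_1,\dots,v_6$ with distinct residue characteristics different from $\ell$. That of $v_1$ may be as large as we like. Define a twisting datum on $S_0$ by taking uniformisers at $v_1,\dots,v_6$ and $1$ elsewhere.

By Proposition~\ref{prop:balance}, $U_{S_0}\oplus\Fl$ contains $R^7$, so $U_{S_0}$ contains $R^6$. By Propositions~\ref{prop:kernel} and~\ref{prop:balance}, the datum extends to a datum $\nu$ on an admissible set $S$ with
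\[
\ker\sigma_\nu\cong(eR)^6\oplus\Fl^3,\qquad \coker\sigma_\nu\cong(eR)^6\oplus\Fl^4 .
\]
At each $v\in S$, either $\nu_v=1$, or $v\nmid\ell$ splits completely in $M$ and $\nu_v$ is the class of a uniformiser. In the first case let $b_v\in k_v^\times$ be a sufficiently small $\ell[M:k]$-th power, and in the second let $b_v$ be that uniformiser. Put $b_S=(b_v)_v\in k_S^\times$. Then $b_S$ has class $\nu$, the element $1+b_S$ is an $\ell$-th power, and both are norms from $M_S^\times$.

\emph{The last six primes.} The norms from $M_S^\times$ surject onto $k_S^\times/\ell=H_S^G$. Choose norms $t,t_1,t_3,t_5$ whose classes span $(\coker\sigma_\nu)^G\cong\Fl^4$, and put
\[
t_2=t/t_1,\qquad t_4=tb_S/t_3,\qquad t_6=t(1+b_S)/t_5 .
\]
These are norms as well, and $t_1t_2+t_3t_4=t_5t_6$. Choose $h_1',\dots,h_6'\in eH_S$ mapping to an $eR$-basis of $e\coker\sigma_\nu$, and put $h_j=h_j'+|G|^{-1}t_j\in H_S$. Then $\sum_ggh_j$ is the class of $t_j$, and the images $q_j$ of the $h_j$ generate $\coker\sigma_\nu$. By semisimplicity,
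\begin{equation}\label{eq:relations}
\Bigl\{(x_j)\in R^6:\sum_jx_jq_j=0\Bigr\}\cong\Fl^2 .
\end{equation}
Choose also $\beta_1,\dots,\beta_6\in\Hom_R(U_S,R)$ that together embed $\ker\sigma_\nu$ into $R^6$.

Lemma~\ref{lem:type} gives $\xi_j\in M_S^\times$ of norm $t_j$ for the type $(h_j,\beta_j)$. By Theorem~C there are $S$-primes $\Pi_j\in\xi_j(M_S^\times)^\ell$ such that
\[
a=\Nm_{M/k}(\Pi_1\Pi_2),\qquad b=\Nm_{M/k}(\Pi_3\Pi_4),\qquad c=\Nm_{M/k}(\Pi_5\Pi_6)
\]
satisfy $a+b=c$. Each $\Pi_j$ yields a marked prime of type $(h_j,\beta_j)$, with place $\fp_j$ and class $y_j$. The six places are distinct. Indeed, if $\fp_i=\fp_j$, then $y_i-gy_j\in U_S$ for some $g\in G$, so $q_i=gq_j$. This forces $i=j$, since the $eq_j$ form a basis over $eR\neq0$. We put
\[
n=b\,(ac)^{(\ell-1)/2},\qquad T=S\cup\{\fp_1,\dots,\fp_6\}.
\]
Then $n$ is a $T$-unit. Its valuation at each $\fp_j$ is $1$ or $(\ell-1)/2$. Its class in $k_S^\times/\ell$ is that of $t^\ell b_S(1+b_S)^{(\ell-1)/2}$, which is $\nu$. In particular $\ell\nmid v_1(n)$, as required for the last assertion of the theorem.

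\emph{The descent.} Let $\sigma$ be the Selmer map of the datum on $T$ given by $n$. Let $z+\sum_jx_jy_j$ lie in $\ker\sigma$, with $z\in U_S$ and $x_j\in R$. The conditions at $S$ give $\sum_jx_jq_j=0$, so $(x_j)$ belongs to the module \eqref{eq:relations}.

Suppose that all $x_j$ vanish. Then $z\in\ker\sigma_\nu$. By Lemma~\ref{lem:ramified}(1) we have $W_{\fp_j}=R\otimes n$, and this meets $R\otimes u_j$ only in $0$. Since the image of $z$ in $H_{\fp_j}$ is $\beta_j(z)\otimes u_j$, we get $\beta_j(z)=0$ for all $j$, hence $z=0$.

Thus $\ker\sigma$ embeds into the trivial module $\Fl^2$. By Proposition~\ref{prop:bound}, the space $J_n(M)/\lambda J_n(M)$ has dimension at most $5$, and $\Gal(M/k(\zeta))$ acts trivially on it.

On the other hand, $C_n$ contains the $k$-point
\[
P=\bigl(ac,\ a(ac)^{(\ell-1)/2}\bigr).
\]
The valuations of $y(P)$ at $(\fp_1,\fp_3)$ are $((\ell+1)/2,\,0)$, and those of $n$ are $((\ell-1)/2,\,1)$. So $y(P)$ and $n$ are independent in $M^\times/\ell$, and the dimension is at least $2$ by Proposition~\ref{prop:descent}(1). Let $r$ be the rank of $J_n(M)$ over $\ZZ[\zeta]$. As $J_n(M)[\lambda]$ has order $\ell$, the dimension equals $r+1$. Therefore $1\le r\le4$.

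\emph{The Mordell--Weil group.} For a prime $p\ne\ell$, one of $v_1,v_2$ has residue characteristic different from $p$. By Lemma~\ref{lem:ramified}(2) at that place, $J_n(M)[p]$ is killed by $\lambda$, so it is zero. Hence $J_n(M)$ embeds into $J_n(M)\otimes\ZZ_\ell$. The group $\Gal(M/k(\zeta))$ has order prime to $\ell$, acts $\ZZ_\ell[\zeta]$-linearly on this module, and acts trivially modulo $\lambda$. By Nakayama's lemma, applied to the complement of the invariants, it acts trivially. It restricts onto $\Gal(Lk/k)$, so $J_n(Lk)=J_n(k)$.

Finally, $J_n(k(\zeta))\otimes\QQ=J_n(M)\otimes\QQ$ is a $\QQ(\zeta)$-vector space of dimension $r$, on which $\Gal(k(\zeta)/k)=\Gal(\QQ(\zeta)/\QQ)$ acts semilinearly. By Galois descent, its invariants have dimension $r$ over $\QQ$. Thus $\rk J_n(k)=r$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
We may enlarge $L$, so assume that it is Galois over $\QQ$ and different from $\QQ$. Take an odd prime $\ell\nmid[L:\QQ]\operatorname{disc}(L)$, and let $k$ and $n$ be as in Theorem~B. Put $A=\Res_{k/\QQ}J_n$. Since $L\otimes_\QQ k=Lk$, we have
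\[
A(L)=J_n(Lk)=J_n(k)=A(\QQ),
\]
and this group has rank between $1$ and $4$.

By Lemma~\ref{lem:ramified}(2), $J_n$ has bad reduction at the place $v$ of Theorem~B. As $J_n$ is a quotient of $A_k$, the variety $A$ has bad reduction at the prime below $v$. This prime can be arbitrarily large, so we obtain infinitely many isogeny classes.
\end{proof}

\begin{proof}[Proof of Corollary~A]
Let $A$ be as in Theorem~A, of rank $r\le4$. The twist $B_0=\Lambda\otimes A_K$ of \cite{MRSi} is an abelian variety over $K$ with $B_0(L)\cong\Lambda\otimes A(L)$, where $\Gal(L/K)$ acts diagonally. The action on $A(L)$ is trivial, so $B_0(L)/B_0(L)_{\mathrm{tors}}\cong\Lambda^{\oplus r}$. Take $B=B_0^{12/r}$.
\end{proof}

\begin{proof}[Proof of Corollary~B]
Let $L_0$ be the algebraic closure of $\QQ$ in $L$. Write $L=L_0(V)$ with $V$ smooth, projective and geometrically integral over $L_0$, and let $B$ be the Albanese variety of $V$. Let $L_1\neq\QQ$ be a Galois number field containing $L_0$. Construct $A=\Res_{k/\QQ}J_n$ for $L_1$ as above, with $v$ lying over a prime above which $B$ has good reduction.

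The inertia group at a place of $L_1k$ above $v$ acts trivially on $T_\ell B$. By Lemma~\ref{lem:ramified}(2), it fixes no non-zero vector of $T_\ell J_n$. Hence $\Hom_{L_1}(B,A)=\Hom_{L_1k}(B,J_n)=0$. A point of $A(L)$ is a morphism $V\to A_{L_0}$, and it induces the zero map on $B$, so it is constant. We conclude that $A(L)=A(L_0)=A(\QQ)$.
\end{proof}

\begin{remark}\label{rem:parity}
In $L=\QQ(\sqrt{-1},\sqrt{17})$, an even number of places lies above each place of $\QQ$. Every abelian variety over $\QQ$ therefore has root number $+1$ over $L$; see \cite{Dok} for this phenomenon. The parity conjecture thus predicts that the rank in Theorem~A is even for this field, and that the exponent $12$ in Corollary~A cannot be replaced by an odd number. We have not determined whether rank $2$ can always be achieved.
\end{remark}

\begin{remark}
The dimension of $A$ in Theorem~A can be bounded in terms of $[L:\QQ]$ alone. Let $L\neq\QQ$ be Galois of degree $g$. At most $\log_2g$ primes divide $g$. The fields $L\cap\QQ(\zeta_\ell)$ for distinct primes $\ell$ are linearly disjoint, so at most $\log_2g$ of them differ from $\QQ$. Hence one of the first $\lfloor2\log_2g\rfloor+1$ odd primes $\ell$ satisfies the hypotheses of Theorem~B. For this prime, $\dim A=(\ell-1)^2/2$.
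\end{remark}

\begin{thebibliography}{99}

\bibitem{ABHS} L.~Alp\"oge, M.~Bhargava, W.~Ho and A.~Shnidman, \emph{Rank stability in quadratic extensions and Hilbert's tenth problem for the ring of integers of a number field}, arXiv:2501.18774.

\bibitem{BB} M.~Bhargava and A.~Burungale, \emph{Hilbert's tenth problem over number fields}, arXiv:2612.08971.

\bibitem{Dok} T.~Dokchitser, \emph{Notes on the parity conjecture}, in: Elliptic curves, Hilbert modular forms and Galois deformations, Birkh\"auser, 2013.

\bibitem{FN} M.~Fischer and A.~C.~Nordentoft, \emph{Diophantine rank stability and non-vanishing of $L$-functions}, arXiv:2606.31646.

\bibitem{FIMR} J.~Friedlander, H.~Iwaniec, B.~Mazur and K.~Rubin, \emph{The spin of prime ideals}, Invent. Math. 193 (2013).

\bibitem{GFP} N.~Garcia-Fritz and H.~Pasten, \emph{Towards Hilbert's tenth problem for rings of integers through Iwasawa theory and Heegner points}, Math. Ann. 377 (2020).

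\bibitem{GT} B.~Green and T.~Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012).

\bibitem{Kai} W.~Kai, \emph{Notes on Mitsui's Prime Number Theorem with Siegel zeros}, arXiv:2209.11816.

\bibitem{Kane} D.~M.~Kane, \emph{An asymptotic for the number of solutions to linear equations in prime numbers from specified Chebotarev classes}, Int. J. Number Theory 9 (2013).

\bibitem{KLR} C.~Khare, M.~Larsen and R.~Ramakrishna, \emph{Constructing semisimple $p$-adic Galois representations with prescribed properties}, Amer. J. Math. 127 (2005).

\bibitem{KP} P.~Koymans and C.~Pagano, \emph{Hilbert's tenth problem via additive combinatorics}, arXiv:2412.01768.

\bibitem{MR10} B.~Mazur and K.~Rubin, \emph{Ranks of twists of elliptic curves and Hilbert's tenth problem}, Invent. Math. 181 (2010).

\bibitem{MR18} B.~Mazur and K.~Rubin, \emph{Diophantine stability}, with an appendix by M.~Larsen, Amer. J. Math. 140 (2018).

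\bibitem{MRSh} B.~Mazur, K.~Rubin and A.~Shlapentokh, \emph{Existential definability and diophantine stability}, J. Number Theory 254 (2024).

\bibitem{MRSi} B.~Mazur, K.~Rubin and A.~Silverberg, \emph{Twisting commutative algebraic groups}, J. Algebra 314 (2007).

\bibitem{McCallum} W.~G.~McCallum, \emph{On the Shafarevich--Tate group of the jacobian of a quotient of the Fermat curve}, Invent. Math. 93 (1988).

\bibitem{Milne} J.~S.~Milne, \emph{Arithmetic duality theorems}, second edition, BookSurge, 2006.

\bibitem{Mitsui} T.~Mitsui, \emph{Generalized prime number theorem}, Japan. J. Math. 26 (1956).

\bibitem{Poonen} B.~Poonen, \emph{Using elliptic curves of rank one towards the undecidability of Hilbert's tenth problem over rings of algebraic integers}, in: Algorithmic number theory (Sydney, 2002), Lecture Notes in Comput. Sci. 2369, Springer, 2002.

\bibitem{Schaefer} E.~F.~Schaefer, \emph{Computing a Selmer group of a Jacobian using functions on the curve}, Math. Ann. 310 (1998).

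\bibitem{Shl} A.~Shlapentokh, \emph{Elliptic curves retaining their rank in finite extensions and Hilbert's tenth problem for rings of algebraic numbers}, Trans. Amer. Math. Soc. 360 (2008).

\bibitem{Zywina} D.~Zywina, \emph{Rank one elliptic curves and rank stability}, preprint, 2025.

\end{thebibliography}

\end{document}
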